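\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\Db}{\mathbf{D}^{\mathrm{b}}}
\newcommand{\oV}{\overline{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
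\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[An obstruction to atomic decompositions for threefolds]{An obstruction to atomic decompositions for derived categories of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that derived categories of smooth projective threefolds cannot be given semi-orthogonal decompositions which are unique up to mutation and compatible with all morphisms $f$ satisfying $\mathrm{R}f_*\cO=\cO$. Hence Halpern-Leistner's formulation of a conjecture of Kontsevich is false in dimension three. This is the smallest dimension in which such decompositions fail to exist. The counterexample is the graph of a birational automorphism of $S\times\PP^1$, where $S$ is an Enriques surface. Our method is based on an invariant of mutations, defined on a subquotient of the numerical Grothendieck group modulo $2$. The same invariant shows that compatibility with blow-ups and $\PP^1$-bundles alone forces a copy of $\Db(S)$ to remain numerically undivided, although it contains many exceptional objects.
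\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The derived category of a smooth projective variety usually has many semi-orthogonal decompositions, and a basic problem is to single out those which reflect its birational geometry. The natural source of decompositions is a \emph{derived contraction}: a morphism $f\colon Y\to X$ of smooth projective varieties with $\mathrm{R}f_*\cO_Y=\cO_X$. It gives
\[
\Db(Y)=\langle \ker f_*,\, f^*\Db(X)\rangle .
\]
Kontsevich conjectured that every $\Db(X)$ has a preferred decomposition, unique up to mutation, which respects such geometric constructions; see \cite[Conjecture 1.1]{ESS}. Halpern-Leistner turned this into a precise statement, the main conjecture of the Noncommutative Minimal Model Program \cite[Conjecture 1]{HL}. There the decompositions are to come from paths of stability conditions, and are also defined relative to a base. If one takes the base to be a point and forgets the paths, the following assertion remains.

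\begin{conjecture}[Kontsevich, Halpern-Leistner]\label{conj}
One can assign to every smooth projective variety $X$ a mutation-equivalence class of semi-orthogonal decompositions of $\Db(X)$ so that the following holds. For every derived contraction $f\colon Y\to X$, some decomposition assigned to $Y$ refines $\langle\ker f_*,f^*\bA_1,\dots,f^*\bA_n\rangle$, where $\langle\bA_1,\dots,\bA_n\rangle$ is a decomposition assigned to $X$.
\end{conjecture}

Elagin, Schneider and Shinder \cite{ESS} call such an assignment an \emph{atomic theory} if only $\ker f_*$ gets subdivided, and they call the components \emph{atoms}. They construct an atomic theory for varieties of dimension at most $2$, equivariantly for any group, with respect to compositions of contractions of the Minimal Model Program (MMP). They observe that this leaves out some derived contractions, for instance the map from an Enriques surface to a point.

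In this paper we show that Conjecture~\ref{conj} holds in dimension at most $2$ and fails in dimension $3$.

\subsection{The counterexample}

We work over an algebraically closed field $\kk$ of any characteristic. Let $S$ be an Enriques surface, assumed to be classical if the characteristic is $2$. Let $L$ be a very ample line bundle on $S$, and let
\[
Y\subset S\times\PP^1\times\PP^1
\]
be a general divisor in $|L\boxtimes\cO(1)\boxtimes\cO(1)|$. Each of the two projections $p_1,p_2\colon Y\to S\times \PP^1$ is the blow-up of a smooth curve, and the projection $\pi\colon S\times\PP^1\to\PP^1$ is a derived contraction:
\begin{equation}\label{eq:diagram}
\begin{tikzcd}
\PP^1 & S\times\PP^1\ar[l,"\pi"'] & Y\ar[l,"p_1"']\ar[r,"p_2"] & S\times\PP^1\ar[r,"\pi"] & \PP^1 .
\end{tikzcd}
\end{equation}

\begin{theorem}[see Theorems~\ref{thm:refinements} and~\ref{thm:threefolds}]\label{thm:main-intro}
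Assume that the self-intersection of $L$ is divisible by $4$ and that $L$ is not numerically divisible by $2$. Then the two decompositions
\[
\Db(Y)=\langle \ker p_{i*},\ p_i^*\ker\pi_*,\ p_i^*\pi^*\Db(\PP^1)\rangle,\qquad i=1,2,
\]
do not have mutation-equivalent refinements. Consequently, Conjecture~\ref{conj} is false for varieties of dimension at most $3$.
\end{theorem}

Line bundles $L$ of this kind exist on every Enriques surface. The refinements in the theorem are arbitrary; in particular they may contain phantom categories. No stability conditions enter the argument, so the failure of \cite[Conjecture 1]{HL} cannot be repaired by a different choice of paths or of central charges. The proof also applies to infinitely many families of properly elliptic surfaces in place of $S$, see Example~\ref{ex:even}.

The dimension cannot be lowered. This is a short deduction from the main theorem of \cite{ESS}.

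\begin{proposition}[see Proposition~\ref{prop:surfaces}]
There is an atomic theory for varieties of dimension at most $2$ and all derived contractions between them.
\end{proposition}

The proof of Theorem~\ref{thm:main-intro} has two ingredients. The first is geometric. The category $\Db(S\times\PP^1)$ consists of two copies of $\Db(S)$, and passing from one side of \eqref{eq:diagram} to the other fixes one copy and twists the other by $L$ (Proposition~\ref{prop:twist}). The contraction $\pi$ singles out a line bundle in each copy, and the twist moves one of them.

The second ingredient shows that no sequence of mutations can move it back. If the Euler form is symmetric, then semi-orthogonal decompositions are numerically orthogonal, and mutations merely permute the summands of the numerical Grothendieck group. The Euler form of $Y$ is not symmetric, even modulo $2$. However, modulo $2$ it becomes symmetric on $\eps^\perp/\eps$, where $\eps=[\omega_Y]-[\cO_Y]$. We prove that $\eps$ lies in a single component of each decomposition in question, and that this remains true after any mutation. The induced orthogonal decomposition of $\eps^\perp/\eps$, which we call the \emph{shadow}, is therefore an invariant of the mutation class (Proposition~\ref{prop:shadow}).

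\begin{remark}
The idea that a trivial Serre functor turns semi-orthogonality into orthogonality goes back to Bridgeland's proof that Calabi--Yau varieties have indecomposable derived categories \cite{Br}. Full exceptional collections in different mutation classes were found by Chang--Haiden--Schroll \cite{CHS} for graded gentle algebras, and by Nordskova \cite{No} on a rational threefold; see also Ouchi--Yoshida \cite{OY}. The geometric examples in these works are produced by spherical twists, which Conjecture~\ref{conj} does not require to preserve the chosen class. The two decompositions in Theorem~\ref{thm:main-intro} are both imposed by the conjecture.
\end{remark}

\subsection{An application to MMP contractions}

In \cite{ESS} a minimal Enriques surface is declared to be a single atom, in agreement with the theory of Hodge atoms of Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY}. For surfaces this is a choice. Our invariant shows that, for the copy of $\Db(S)$ which appears as the kernel of a $\PP^1$-bundle, the axioms leave no such choice at the numerical level.

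\begin{theorem}[see Theorem~\ref{thm:undivided}]\label{thm:undivided-intro}
Consider any atomic theory which is compatible with the projection $\rho\colon S\times\PP^1\to S$ and with blow-ups of smooth curves in $S\times\PP^1$. Then exactly one of the atoms making up $\ker\rho_*\cong\Db(S)$ has a nonzero numerical Grothendieck group. In particular, none of them is generated by an exceptional object.
\end{theorem}

Finally, let us say what is not proved here. The projection $\pi$ is not an MMP contraction, and we do not decide whether the theory of \cite{ESS} extends to MMP contractions of threefolds. Our results show that some restriction on the contractions is necessary from dimension three on, and they constrain every such extension.

\section{Preliminaries}

By a \emph{variety} we mean a smooth projective connected scheme over $\kk$. All functors between derived categories are derived.

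\subsection{Mutations and refinements}

We refer to \cite{BK} for semi-orthogonal decompositions (SODs). In an SOD $\Db(X)=\langle\bA_1,\dots,\bA_n\rangle$ we have $\Hom(\bA_j,\bA_i)=0$ for $j>i$. Every component is admissible and is determined by the remaining ones. A \emph{mutation} replaces two adjacent components $\bA_i,\bA_{i+1}$ by $\bA_{i+1},R_{\bA_{i+1}}\bA_i$ or by $L_{\bA_i}\bA_{i+1},\bA_i$. Here, for $F\in{}^\perp\bA$, the object $L_\bA F\in\bA^\perp$ is characterised by the existence of a morphism $F\to L_\bA F$ with cone in $\bA$, and $R_\bA$ is the inverse equivalence. Note that a mutation changes at most one of the $n$ subcategories.

A \emph{refinement} of an SOD is obtained by replacing each component by an SOD of that component.

\begin{lemma}\label{lem:refine}
Let $\cA$ and $\cB$ be mutation-equivalent SODs. Then every refinement of $\cA$ is mutation-equivalent to a refinement of $\cB$.
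\end{lemma}

\begin{proof}
We may assume that $\cB$ is obtained by mutating one component of $\cA$ through its neighbour. The mutation functor through $\langle\bB_1,\dots,\bB_m\rangle$ is a composition of the mutation functors through the $\bB_j$. So it suffices to move the pieces of the first component, one at a time, through the pieces of its neighbour.
\end{proof}

\subsection{Blow-ups and $\PP^1$-bundles}

We use two special cases of Orlov's formulas \cite{Or}. First, let $\rho\colon S\times\PP^1\to S$ be the projection and let $h$ be the pull-back of the class of a point of $\PP^1$. Then
\begin{equation}\label{eq:bundle}
\Db(S\times\PP^1)=\langle\Db(S)(-h),\Db(S)\rangle,\qquad \ker\rho_*=\Db(S)(-h).
\end{equation}
Here and below we omit pull-backs from $S$ in the notation.

Second, let $p\colon Y\to X$ be the blow-up of a smooth curve $C$ in a threefold, with exceptional divisor $E$. Then $\omega_Y=p^*\omega_X(E)$, and $\ker p_*$ is equivalent to $\Db(C)$ by an equivalence taking $\cO_E(E)$ to $\cO_C$. For $F\in\Db(X)$ there is an exact triangle
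\begin{equation}\label{eq:triangle}
p^*F\to p^*F(E)\to p^*F\otimes\cO_E(E),
\end{equation}
whose third term lies in $\ker p_*$. Its second term is $p^!F$, and hence lies in $(\ker p_*)^\perp$. Thus
\begin{equation}\label{eq:left}
L_{\ker p_*}(p^*F)\cong p^*F(E).
\end{equation}

\subsection{Numerical Grothendieck groups}

Let $N(X)$ be the quotient of $K_0(X)$ by the kernel of the Euler form $\chi$. It is a commutative ring and a free abelian group of finite rank, and pull-backs induce ring homomorphisms. For an admissible subcategory $\bA\subset\Db(X)$, let $N(\bA)\subset N(X)$ be the subgroup generated by the objects of $\bA$. Since the inclusion of $\bA$ has both adjoints, $N(\bA)$ is also the quotient of $K_0(\bA)$ by the kernel of its own Euler form. An SOD gives a direct sum decomposition $N(X)=\bigoplus N(\bA_i)$, with respect to which $\chi$ is block triangular. In particular, $\chi$ is unimodular on $N(X)$ if and only if it is unimodular on each $N(\bA_i)$.

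We put
\[
V(X)=N(X)\otimes\FF_2,\qquad V(\bA)=N(\bA)\otimes\FF_2\subset V(X),
\]
and keep the letter $\chi$ for the Euler form modulo $2$. Serre duality reads
\begin{equation}\label{eq:serre}
\chi(a,b)=\chi(b,a\cdot[\omega_X]),\qquad a,b\in V(X).
\end{equation}

\begin{lemma}\label{lem:component}
Assume that $N(X)$ is unimodular, and let $\Db(X)=\langle\bA_1,\dots,\bA_n\rangle$. Then $\chi$ is non-degenerate on each $V(\bA_i)$. A vector $x\in V(X)$ lies in $V(\bA_k)$ if and only if
\[
\chi(x,V(\bA_i))=0\ \text{ for } i<k,\qquad \chi(V(\bA_i),x)=0\ \text{ for } i>k.
\]
\end{lemma}

\begin{proof}
The first claim and the necessity of the conditions are clear. Conversely, write $x=\sum x_i$ with $x_i\in V(\bA_i)$. If $k>1$, then $\chi(x_1,V(\bA_1))=\chi(x,V(\bA_1))=0$, so $x_1=0$. Continuing in this way we get $x_i=0$ for all $i<k$. Starting from $x_n$, we likewise get $x_i=0$ for all $i>k$.
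\end{proof}

\begin{example}\label{ex:curve}
Let $C$ be a curve of genus $g$. Then $N(C)\cong\ZZ^2$ by rank and degree, and
\[
\chi\big((r,d),(r',d')\big)=(1-g)rr'+rd'-r'd
\]
is unimodular. If $g$ is odd, then $\chi(v,v)=0$ for all $v\in V(C)$. In this case $\chi$ is degenerate on every line in $V(C)$. Hence, in any SOD of $\Db(C)$, one component $\bA$ has $V(\bA)=V(C)$.
\end{example}

\section{Semi-orthogonal decompositions modulo $2$}

In this section $Y$ is a variety such that $N(Y)$ is unimodular.

\begin{definition}\label{def:symm}
A nonzero vector $\eps\in V(Y)$ is \emph{symmetrising} if
\begin{enumerate}
\item[(a)] $\chi(\eps,x)=\chi(x,\eps)$ for all $x\in V(Y)$, and $\chi(\eps,\eps)=0$;
\item[(b)] the form $\chi$ is symmetric on the hyperplane $\eps^\perp=\{x\mid\chi(\eps,x)=0\}$.
\end{enumerate}
\end{definition}

Fix a symmetrising vector $\eps$. Then $\chi$ induces a non-degenerate symmetric bilinear form on
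\[
\oV=\eps^\perp/\FF_2\eps .
\]
For an admissible subcategory $\bA\subset\Db(Y)$, let $\oV(\bA)$ be the image of $V(\bA)\cap\eps^\perp$ in $\oV$.

\begin{definition}
An SOD $\Db(Y)=\langle\bA_1,\dots,\bA_n\rangle$ is \emph{adapted} if $\eps\in V(\bA_k)$ for some $k$. The \emph{shadow} of an adapted SOD is the unordered collection of subspaces $\oV(\bA_1),\dots,\oV(\bA_n)$ of $\oV$.
\end{definition}

\begin{proposition}\label{prop:shadow}
Let $\cA=\langle\bA_1,\dots,\bA_n\rangle$ be an adapted SOD of $\Db(Y)$.
\begin{enumerate}
\item The space $\oV$ is the orthogonal direct sum of the subspaces $\oV(\bA_i)$.
\item Every SOD mutation-equivalent to $\cA$ is adapted and has the same shadow.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\eps\in V(\bA_k)$. For $i\ne k$, semi-orthogonality says that one of the functionals $\chi(\eps,-)$ and $\chi(-,\eps)$ vanishes on $V(\bA_i)$. These functionals are equal, so
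\begin{equation}\label{eq:twosided}
\chi(\eps,V(\bA_i))=\chi(V(\bA_i),\eps)=0\qquad\text{for all } i\ne k.
\end{equation}

(1) By \eqref{eq:twosided}, the hyperplane $\eps^\perp$ is the direct sum of $V(\bA_k)\cap\eps^\perp$ and the subspaces $V(\bA_i)$ with $i\neq k$. The vector $\eps$ lies in the first summand. Therefore $\oV=\bigoplus\oV(\bA_i)$. This decomposition is semi-orthogonal for a symmetric form, and hence orthogonal.

(2) It is enough to consider an SOD $\cA'$ obtained from $\cA$ by a single mutation, which replaces a component $\bA_j$ by $\bA_j'$ and keeps the other subcategories. If $j\neq k$, then $\bA_k$ is still a component, and $\cA'$ is adapted. If $j=k$, then \eqref{eq:twosided} and Lemma~\ref{lem:component}, applied to $\cA'$, give $\eps\in V(\bA_k')$. So $\cA'$ is adapted in this case too. We can now apply (1) to both SODs. It shows that $\oV(\bA_j)$ and $\oV(\bA_j')$ are both equal to the orthogonal complement of $\bigoplus_{i\ne j}\oV(\bA_i)$.
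\end{proof}

We will use the invariance of the shadow in the following form, which requires no knowledge of the refinements involved.

\begin{proposition}\label{prop:commute}
For $i=1,2$, let $\bB_i$ be a component of an SOD $\cS_i$ of $\Db(Y)$. Assume that $\cS_1$ and $\cS_2$ have adapted refinements which are mutation-equivalent. Then the subspaces $\oV(\bB_1)$ and $\oV(\bB_2)$ are non-degenerate, and the orthogonal projectors of $\oV$ onto them commute.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:shadow}, the two refinements have the same shadow, which is an orthogonal decomposition of $\oV$. By \eqref{eq:twosided}, the subspace $\oV(\bB_i)$ is the sum of the subspaces $\oV(\bA)$, where $\bA$ runs over the pieces into which $\bB_i$ is subdivided. So each of the two subspaces is a sum of some summands of one and the same orthogonal decomposition.
\end{proof}

\section{A birational automorphism of $S\times\PP^1$}

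\subsection{Even surfaces}

We write $\Num(S)$ for the lattice of divisors on a surface $S$ modulo numerical equivalence, and $(L\cdot M)$ for the intersection number.

\begin{definition}
We call a surface $S$ \emph{even} if $\mathrm{H}^\bullet(S,\cO_S)=\kk$ and the lattice $\Num(S)$ is even and unimodular.
\end{definition}

\begin{example}\label{ex:even}
The surface $\PP^1\times\PP^1$ is even, of Picard rank $2$. An Enriques surface (classical in characteristic $2$) is even, of Picard rank $10$, see \cite{CDL}.

Over $\CC$, take a rational elliptic surface with a section and perform logarithmic transformations of the same even multiplicity $m$ in two smooth fibres, see \cite[Chapter V]{BHPV}. The result is a projective surface with $p_g=q=0$, so $\Num(S)$ is unimodular of rank $b_2=10$. By the canonical bundle formula, $K_S$ is numerically $m-2$ times a reduced multiple fibre. Since $(D\cdot D)\equiv(D\cdot K_S)\pmod 2$ for all $D$, this surface is even. It is properly elliptic for $m\ge4$.
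\end{example}

\begin{lemma}\label{lem:even}
Let $S$ be an even surface of Picard rank $r$.
\begin{enumerate}
\item The lattice $N(S)$ is unimodular of rank $r+2$.
\item The map $L\mapsto[L]$ induces an injective homomorphism from $\Num(S)/2$ to the group of units of $V(S)$.
\item We have $K_S\in2\Num(S)$, and $[\omega_S]=1$ in $V(S)$.
\item If $r>2$, there is a very ample line bundle $L$ on $S$ such that
\begin{equation}\label{eq:L}
L\notin2\Num(S)\qquad\text{and}\qquad \chi(S,L^{-1})\ \text{is odd}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Riemann--Roch, the rank, the first Chern class and the Euler characteristic identify $N(S)$ with $\ZZ\oplus\Num(S)\oplus\ZZ$. Take the basis consisting of $[\cO_S]$, the classes $[L_i]-1$ for a basis $L_i$ of $\Num(S)$, and the class $[\cO_s]$ of a point. In this basis $\chi$ is block anti-triangular, with anti-diagonal blocks $1$, $\big(-(L_i\cdot L_j)\big)$ and $1$.

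(2) The class $[L]\in N(S)$ depends only on the numerical class of $L$, and
\begin{equation}\label{eq:product}
([L]-1)([M]-1)=(L\cdot M)[\cO_s].
\end{equation}
As $(L\cdot L)$ is even, we get $[L]^2=1$ in $V(S)$. So the homomorphism is well defined. It is injective because $c_1\colon V(S)\to\Num(S)/2$ recovers $L$.

(3) For all $D$ we have $(K_S\cdot D)\equiv(D\cdot D)\equiv0\pmod2$. By unimodularity $K_S\in2\Num(S)$. Now apply (2).

(4) The function $\chi(S,L^{-1})-1=\frac12(L\cdot L)+\frac12(L\cdot K_S)$ is a polynomial on $\Num(S)$ of degree $2$, with integer coefficients and no constant term. Since $r>2$, the Chevalley--Warning theorem gives a nontrivial zero of its reduction on $\Num(S)/2$. Any class in $\Num(S)/2$ has a very ample representative, obtained by adding a large even multiple of an ample class.
\end{proof}

For an Enriques surface $\chi(S,L^{-1})=1+\frac12(L\cdot L)$, so \eqref{eq:L} is the assumption of Theorem~\ref{thm:main-intro}.

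\subsection{The threefold $Y_L$}

Let $S$ be an even surface and $X=S\times\PP^1$, with projections $\rho\colon X\to S$ and $\pi\colon X\to\PP^1$. Both are derived contractions.

For a very ample line bundle $L$ on $S$, let $Y=Y_L\subset S\times\PP^1\times\PP^1$ be a general divisor of class $L+h_1+h_2$, where $h_i$ is the pull-back of a point from the $i$-th factor $\PP^1$. Let $p_i\colon Y\to X$ be the projection which retains the $i$-th factor $\PP^1$, so that $p_i^*h=h_i$. Put $\bK_i=\ker p_{i*}$.

\begin{lemma}\label{lem:geometry}
The morphism $p_i$ is the blow-up of a smooth connected curve $C_i\subset X$ of odd genus. Its exceptional divisor $E_i$ and the canonical class of $Y$ satisfy
\[
E_1=L+h_1-h_2,\qquad E_2=L+h_2-h_1,\qquad K_Y=K_S+L-h_1-h_2.
\]
\end{lemma}

\begin{proof}
By symmetry we take $i=1$. If $y_0,y_1$ are coordinates on the second factor $\PP^1$, then $Y$ has equation $y_0f_0+y_1f_1=0$, where $f_0,f_1$ are general sections of the very ample line bundle $L(h)$ on $X$. By Bertini's theorem, $C_1=\{f_0=f_1=0\}$ is a smooth connected curve, and $Y$ is its blow-up. On $Y$ we have $(f_0,f_1)=e\cdot(y_1,-y_0)$, where $e$ is an equation of $E_1$. This gives the class of $E_1$. Adjunction gives $K_Y$, as well as
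\[
2g(C_1)-2=(K_S+2L)\cdot(L+h)^2=2(K_S\cdot L)+4(L\cdot L).
\]
Since $(K_S\cdot L)$ is even, $g(C_1)$ is odd.
\end{proof}

The next proposition explains the choice of $Y$, although the proofs below use only its numerical counterpart \eqref{eq:twist}. Its first claim is a threefold version of the computation for links of type~II over a curve in \cite[Appendix A]{ESS}.

\begin{proposition}\label{prop:twist}
The SODs $\langle\bK_i,\Db(S)(-h_i),\Db(S)\rangle$ of $\Db(Y)$, for $i=1,2$, are related by two mutations. These mutations send $F(-h_1)$ to $(F\otimes L)(-h_2)$ for every $F\in\Db(S)$, and do not move the last component.
\end{proposition}

\begin{proof}
By \eqref{eq:left} and Lemma~\ref{lem:geometry}, we have
\[
L_{\bK_1}\big(F(-h_1)\big)\cong F(E_1-h_1)\cong(F\otimes L)(-h_2).
\]
So one mutation takes the first SOD to $\langle\Db(S)(-h_2),\bK_1,\Db(S)\rangle$. Now mutate $\bK_1$ to the left. The resulting SOD has the same last two components as the second SOD, and hence coincides with it.
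\end{proof}

\begin{proposition}\label{prop:Y}
The lattice $N(Y)$ is unimodular, and $\eps=[\omega_Y]-1\in V(Y)$ is a symmetrising vector. Moreover, the following hold for $i=1,2$.
\begin{enumerate}
\item The pull-back $p_i^*$ induces an isometry $V(X)\cong\oV$.
\item Every refinement of $\langle\bK_i,p_i^*\Db(X)\rangle$ is adapted.
\item For every $F\in\Db(S)$ we have
\begin{equation}\label{eq:twist}
[F(-h_2)]=[(F\otimes L^{-1})(-h_1)]\quad\text{in }\oV.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
The category $\Db(Y)$ has an SOD into $\Db(C_i)$ and two copies of $\Db(S)$. So $N(Y)$ is unimodular by Example~\ref{ex:curve} and Lemma~\ref{lem:even}(1).

In $K_0(\PP^1)$ we have $[\cO(-2)]=2[\cO(-1)]-1$. Together with Lemma~\ref{lem:even}(3), this gives $[\omega_X]=1$ in $V(X)$. By \eqref{eq:serre}, the form $\chi$ is symmetric on $V(X)$. It also follows that
\[
\eps=[\cO(E_i)]-1=[\cO_{E_i}(E_i)]\in V(\bK_i)
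\]
for both values of $i$. Under $V(\bK_i)\cong V(C_i)$ the vector $\eps$ corresponds to $[\cO_{C_i}]$. Hence $\eps\ne0$, and $\chi(\eps,\eps)=1-g(C_i)=0$ in $\FF_2$.

By Lemma~\ref{lem:geometry}, $\omega_Y$ is a tensor product of line bundles pulled back from $S$ and from the two factors $\PP^1$. The class of each of them has square $1$ in $V(Y)$, by Lemma~\ref{lem:even}(2) and the formula for $[\cO(-2)]$. Thus $[\omega_Y]^2=1$, that is, $\eps\cdot[\omega_Y]=\eps$. By \eqref{eq:serre} we obtain $\chi(\eps,-)=\chi(-,\eps)$. This proves condition (a) of Definition~\ref{def:symm}.

By semi-orthogonality $p_i^*V(X)\subset\eps^\perp$. The subspace $p_i^*V(X)$ has codimension $2$ in $V(Y)$ and does not contain $\eps$. Therefore
\begin{equation}\label{eq:perp}
\eps^\perp=\FF_2\eps\oplus p_i^*V(X),\qquad V(\bK_i)\cap\eps^\perp=\FF_2\eps.
\end{equation}
This proves condition (b) and claim (1). Claim (2) follows from Example~\ref{ex:curve}, because $\eps\in V(\bK_i)$ and $g(C_i)$ is odd.

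For (3), note that $F(-h_2)\cong(F\otimes L^{-1})(-h_1+E_1)$. By \eqref{eq:triangle}, the difference of the two classes in \eqref{eq:twist}, taken in $V(Y)$, lies in $V(\bK_1)$. Both classes lie in $\eps^\perp$, as one is pulled back by $p_2$ and the other by $p_1$. By \eqref{eq:perp} the difference is a multiple of $\eps$.
\end{proof}

\subsection{Two decompositions without equivalent refinements}

\begin{theorem}\label{thm:refinements}
Let $S$ be an even surface, and let $L$ be a very ample line bundle on $S$ satisfying \eqref{eq:L}. Consider the SODs
\[
\cS_i=\langle\bK_i,\ p_i^*\ker\pi_*,\ p_i^*\pi^*\Db(\PP^1)\rangle,\qquad i=1,2,
\]
of $\Db(Y_L)$. Then no refinement of $\cS_1$ is mutation-equivalent to a refinement of $\cS_2$.
\end{theorem}

\begin{proof}
Suppose that such refinements exist. They are adapted by Proposition~\ref{prop:Y}(2). Let $W_i=\oV(p_i^*\pi^*\Db(\PP^1))$. By Proposition~\ref{prop:commute}, the orthogonal projectors $P_1,P_2$ of $\oV$ onto $W_1,W_2$ commute.

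The subspace $W_i$ has the basis
\[
o=[\cO_Y],\qquad a_i=[\cO_Y(-h_i)].
\]
This basis is orthonormal, since $p_i^*\pi^*$ is fully faithful and the form on $\oV$ is symmetric. Thus $P_i(x)=\chi(o,x)\,o+\chi(a_i,x)\,a_i$. By \eqref{eq:twist} we have $a_2=[L^{-1}(-h_1)]$ in $\oV$, and so, by \eqref{eq:L},
\[
\chi(a_2,a_1)=\chi(a_1,a_2)=\chi(S,L^{-1})=1\in\FF_2 .
\]
It follows that $P_1(a_2)=a_1$ and $P_2(a_1)=a_2$. As the projectors commute,
\[
a_1=P_1P_2(a_2)=P_2P_1(a_2)=a_2 .
\]
By Proposition~\ref{prop:Y}(1), this means that $[\cO(-h)]=[L^{-1}(-h)]$ in $V(X)$. By \eqref{eq:bundle} we get $[L^{-1}]=1$ in $V(S)$. Now Lemma~\ref{lem:even}(2) gives $L\in2\Num(S)$, which contradicts \eqref{eq:L}.
\end{proof}

\begin{example}
The obstruction vanishes for $S=\PP^1\times\PP^1$. Indeed, for $L=\cO(a,b)$ the number $\chi(S,L^{-1})=(1-a)(1-b)$ is odd only when $a$ and $b$ are both even. So $a_1$ and $a_2$ are either equal or orthogonal, and the projectors $P_1,P_2$ commute.
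\end{example}

\section{Atomic theories}

\subsection{Basics}

Following \cite[\S4.1]{ESS}, an \emph{atomic domain} is a subcategory $\cV$ of the category of varieties all of whose morphisms are derived contractions.

\begin{definition}\label{def:atomic}
A \emph{weak atomic theory} for $\cV$ specifies, for each $X$ in $\cV$, a set of SODs of $\Db(X)$, called \emph{atomic}, subject to two conditions.
\begin{enumerate}
\item[(A1)] The atomic SODs of $\Db(X)$ form a single mutation-equivalence class.
\item[(A2)] For each $f\colon Y\to X$ in $\cV$, there are an atomic SOD $\cA$ of $\Db(X)$ and an atomic SOD of $\Db(Y)$ which refines $\langle\ker f_*,f^*\cA\rangle$.
\end{enumerate}
It is an \emph{atomic theory} if the refinement in (A2) can be chosen to subdivide only $\ker f_*$.
\end{definition}

The second notion is that of \cite[Definition 1.2]{ESS}. Conjecture~\ref{conj} asks for a weak atomic theory for all varieties and all derived contractions. We prove our negative results for the weak notion and our positive result for the strong one.

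\begin{lemma}\label{lem:every}
In a weak atomic theory, let $f\colon Y\to X$ be a morphism in $\cV$. Then for \emph{every} atomic SOD $\cB$ of $\Db(X)$, some atomic SOD of $\Db(Y)$ refines $\langle\ker f_*,f^*\cB\rangle$.
\end{lemma}

\begin{proof}
Take $\cA$ as in (A2). It is mutation-equivalent to $\cB$ by (A1). Since $f^*$ is fully faithful, $\langle\ker f_*,f^*\cA\rangle$ is mutation-equivalent to $\langle\ker f_*,f^*\cB\rangle$. Now apply Lemma~\ref{lem:refine}.
\end{proof}

\subsection{Threefolds}

\begin{theorem}\label{thm:threefolds}
Let $S$ be an even surface of Picard rank greater than $2$, and let $L$ be as in Lemma~\ref{lem:even}(4). Then no atomic domain containing the three morphisms
\[
p_1,p_2\colon Y_L\to S\times\PP^1,\qquad \pi\colon S\times\PP^1\to\PP^1
\]
admits a weak atomic theory. In particular, there is no weak atomic theory for varieties of dimension at most $3$ and all derived contractions between them.
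\end{theorem}

\begin{proof}
Suppose that a weak atomic theory exists. By (A2) for $\pi$, some atomic SOD $\cB$ of $\Db(S\times\PP^1)$ refines $\langle\ker\pi_*,\pi^*\Db(\PP^1)\rangle$. By Lemma~\ref{lem:every}, for each $i=1,2$ there is an atomic SOD of $\Db(Y_L)$ which refines $\langle\bK_i,p_i^*\cB\rangle$, and hence refines $\cS_i$. These two SODs are mutation-equivalent by (A1). This contradicts Theorem~\ref{thm:refinements}. For the last statement, take $S$ to be an Enriques surface.
\end{proof}

\subsection{Surfaces}

We recall the result of \cite[Theorem 1.3 and \S\S4.2--4.3]{ESS}, for the trivial group. There is an atomic theory for varieties of dimension at most $2$ and those derived contractions whose generic fibre is geometrically rational. If $Y$ is a surface of non-negative Kodaira dimension and $f\colon Y\to X$ is the morphism to its minimal model, then the class assigned to $Y$ is that of $\langle\cK(f),f^*\Db(X)\rangle$. Here $\cK(f)$ is the SOD of $\ker f_*$ given by a factorisation of $f$ into blow-ups of points. Up to mutation, it does not depend on the factorisation.

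\begin{proposition}\label{prop:surfaces}
There is an atomic theory for varieties of dimension at most $2$ and all derived contractions between them.
\end{proposition}

\begin{proof}
A derived contraction between varieties of the same dimension is birational. In relative dimension one the generic fibre is a regular conic. It has a rational point by Tsen's theorem, so it is $\PP^1$. A surface $Y$ with $\mathrm{H}^\bullet(Y,\cO_Y)=\kk$ and negative Kodaira dimension is rational. Hence the only derived contractions not covered by \cite{ESS} are the maps $Y\to\Spec\kk$, where $Y$ is a surface of non-negative Kodaira dimension with $\mathrm{H}^\bullet(Y,\cO_Y)=\kk$.

We change the theory of \cite{ESS} on these surfaces only. For such $Y$, with minimal model $f\colon Y\to X$, we declare the mutations of
\[
\langle\cK(f),\ f^*(\cO_X^\perp),\ \langle\cO_Y\rangle\rangle
\]
to be atomic. Then (A2) holds for $Y\to\Spec\kk$. Every other derived contraction involving such a surface is a birational morphism $g\colon Y'\to Y$ between two of them. For $g$, condition (A2) holds because $fg$ is the morphism to the minimal model of $Y'$, and we may take $\cK(fg)=\langle\cK(g),g^*\cK(f)\rangle$. In both cases only the kernel is subdivided.
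\end{proof}

\subsection{Atoms of $\PP^1$-bundles}

The last result uses only MMP contractions and isomorphisms.

\begin{theorem}\label{thm:undivided}
Let $S$ be an even surface of Picard rank $r>2$. Suppose that a weak atomic theory is given on a domain which contains $\rho\colon S\times\PP^1\to S$ and every morphism to $S\times\PP^1$ that is the blow-up of a smooth curve. Let
\[
\Db(S\times\PP^1)=\langle\bB_1(-h),\dots,\bB_m(-h),\bA_1,\dots,\bA_n\rangle
\]
be an atomic SOD refining \eqref{eq:bundle}, so that $\Db(S)=\langle\bB_1,\dots,\bB_m\rangle$. Then $N(\bB_j)\ne0$ for exactly one $j$.
\end{theorem}

\begin{proof}
The form $\chi$ is symmetric on $V(S)$ by Lemma~\ref{lem:even}(3), so $V(S)=\bigoplus V(\bB_j)$ is an orthogonal decomposition. Let $e_1,\dots,e_m$ be the corresponding projectors. The group $\Gamma=\Num(S)/2$ acts on $V(S)$ by isometries, through multiplication by line bundles.

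We first show that all $\Gamma$-conjugates of $e_1,\dots,e_m$ commute with one another. Represent a given element of $\Gamma$ by a very ample line bundle $L$, and consider $Y_L$. By Lemma~\ref{lem:every} and (A1), the two SODs
\[
\langle\bK_i,\ \bB_1(-h_i),\dots,\bB_m(-h_i),\ \bA_1,\dots,\bA_n\rangle,\qquad i=1,2,
\]
have mutation-equivalent refinements, and these are adapted by Proposition~\ref{prop:Y}(2). Identify $V(S)$ with the orthogonal summand $\oV(\Db(S)(-h_1))$ of $\oV$. Then $\oV(\bB_j(-h_1))$ is $V(\bB_j)$, and $\oV(\bB_k(-h_2))$ is $[L^{-1}]\cdot V(\bB_k)$ by \eqref{eq:twist}. By Proposition~\ref{prop:commute}, $e_j$ commutes with $[L^{-1}]\,e_k\,[L]$ for all $j,k$. As the element of $\Gamma$ was arbitrary, our claim follows.

Let $V(S)=U_1\oplus\dots\oplus U_t$ be the decomposition into nonzero joint eigenspaces of these commuting projectors. Each $V(\bB_j)$ is a sum of some of the $U_\alpha$, and $\Gamma$ permutes the $U_\alpha$. It remains to prove that $t=1$.

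By unimodularity there are line bundles $L,M$ with $(L\cdot M)=1$. So, by \eqref{eq:product} and the proof of Lemma~\ref{lem:even}(1), the ring $V(S)$ is spanned by line bundles. Hence the sum of the $U_\alpha$ over a $\Gamma$-orbit is an ideal. The ring $V(S)$ is local, because classes of rank zero are nilpotent, so it is not a direct sum of two nonzero ideals. Thus $\Gamma$ permutes the $U_\alpha$ transitively.

Suppose that $t>1$. Then some $L\in\Gamma$ moves one of the $U_\alpha$. Since $\Gamma$ is abelian and acts transitively, $L$ moves all of them, and it exchanges them in pairs because $[L]^2=1$. Multiplication by $[L]-1$ therefore has rank $\frac12\dim V(S)=\frac12(r+2)>2$. On the other hand, by \eqref{eq:product} its image is contained in the span of $[L]-1$ and $[\cO_s]$. This contradiction shows that $t=1$.
\end{proof}

In Theorem~\ref{thm:undivided} each $N(\bB_j)$ has rank $0$ or $r+2$. So no $\bB_j$ is generated by an exceptional object, which completes the proof of Theorem~\ref{thm:undivided-intro}.

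\end{document}
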